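\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\PCob}{\underline{\Omega}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\MGL}{\mathrm{MGL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\colim}{colim}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
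\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[Localization for derived algebraic bordism]{Localization for Derived Algebraic Bordism in Positive and Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that derived algebraic bordism satisfies the localization exact sequence over every field and every Dedekind domain. The schemes may be arbitrarily singular, no prime is inverted, and neither resolution of singularities nor weak factorization is used. It follows that bordism is homotopy invariant and specializes to Chow groups and to the Grothendieck group of coherent sheaves. Combining localization with the Hopkins--Morel isomorphism of Bachmann and Hopkins, we identify bordism with the geometric part of Borel--Moore $\MGL$-homology.
\end{abstract}

\maketitle

\section{Introduction}

\begin{flushright}
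\emph{Divide each difficulty into as many parts as possible.} ---~Descartes
\end{flushright}

A topologist computes the bordism of a space by cutting it into simpler pieces. The algebraic counterpart of this method is the \emph{localization sequence}
\[
\Omega_*(Z)\xrightarrow{i_*}\Omega_*(X)\xrightarrow{j^!}\Omega_*(U)\to 0
\]
of a closed embedding $i\colon Z\to X$ with open complement $j\colon U\to X$. Levine and Morel \cite{LM} proved its exactness over fields of characteristic $0$, using resolution of singularities and weak factorization. Much of the subject rests on this result, including the generalized degree formula, the comparisons with Chow groups \cite{LM} and $G$-theory \cite{Dai}, and Levine's comparison with $\MGL$ \cite{Lev}.

Building on the work of Lowrey and Sch\"urg \cite{LS}, Annala \cite{Ann} constructed bordism groups $\Omega^S_*(X)$ over a general base $S$, with quasi-smooth derived schemes as cycles. Localization over a regular base is the first open problem of \cite[\S9.1]{Ann}, and the three comparisons appear there as Problems 2, 4 and 6. Over fields and certain discrete valuation rings, Annala \cite{AnnS} proved that $j^!$ is surjective after inverting the residual characteristic exponent. The kernel of $j^!$ was left undetermined.

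There has been recent progress on neighboring questions. Bachmann and Hopkins \cite{BH} proved the Hopkins--Morel isomorphism over every base. Buchanan \cite{Buc} sketched a proof that the cobordism ring of a Noetherian local ring is the Lazard ring $\Lb$. Granting the resolution of singularities announced in December 2026 (see \cite[\S1]{CD}), he also records the comparison with $\MGL$ for smooth quasi-projective schemes over a perfect field. We treat singular schemes, imperfect fields and mixed characteristic, and we do not use the announced resolution.

\begin{thmA}
Let $S$ be the spectrum of a field or of a Dedekind domain. Then the localization sequence for $\Omega^S_*$ is exact for every closed embedding of quasi-projective derived $S$-schemes.
\end{thmA}

\begin{thmB}
Let $S$ be as above. For every quasi-projective derived $S$-scheme $X$, there are natural isomorphisms
\begin{gather*}
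\Zb_a\otimes_\Lb\Omega^S_*(X)\cong\CH_*(X_\cl),\qquad
\Zb_m\otimes_\Lb\Omega^S_*(X)\cong G_0(X),\\
\Omega^S_*(X)\cong\MGL^\BM_{2*,*}(X/S),
\end{gather*}
where $\Zb_a$ and $\Zb_m$ denote the integers with the formal group laws $x+y$ and $x+y-xy$.
\end{thmB}

Only the last isomorphism depends on \cite{BH}. Theorem A and the statement about $G_0$ also hold over regular bases that are quasi-projective over such an $S$, and over excellent regular bases of characteristic $0$ or of dimension at most $3$. We do not reach every regular Noetherian base.

The proof has two main steps. First, we replace resolution by an elementary statement: finitely many divisors on a projective space become monomial after blowups along regular embeddings, if singular intermediate schemes are allowed. The argument adds one variable at a time, as in \cite{BP}. It combines expansions in powers of a polynomial, familiar from Mac Lane's work \cite{Mac}, with the toric treatment of hypersurfaces (cf.\ \cite{Tev}) and the monomial principalization of Goward and Harris \cite{Gow,Har}. Second, we invert $j^!$ modulo classes on $Z$. Instead of extending a cycle across $Z$, we extend the ingredients of a formula for its class. This formula is modeled on Fulton's construction of intersection products \cite{Ful} and Siebert's description of virtual classes \cite{Sie}.

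\subsection*{Contents of the article}
Section \ref{s:prelim} recalls algebraic bordism and proves two formulas with scheme-theoretic supports. Section \ref{s:mono} contains the monomialization theorem, from which we deduce d\'evissage in Section \ref{s:dev}. Theorem A is proved in Section \ref{s:loc}. In Section \ref{s:deg} we establish the generalized degree formula, and in Section \ref{s:comp} we prove Theorem B.

\section{Algebraic bordism and two formulas}\label{s:prelim}

Throughout, $S$ is a connected regular Noetherian scheme of finite Krull dimension with an ample line bundle. Derived schemes are quasi-projective over $S$, and their fiber products are derived. A \emph{variety} is an integral classical quasi-projective $S$-scheme. A \emph{modification} is a projective birational morphism of varieties.

\subsection{Recollections}

The group $\PCob_*(X)$ is generated by \emph{cycles} $[V\to X]$, where $V$ is quasi-smooth over $S$ and projective over $X$. It is graded by the virtual dimension of $V$ over $S$. The relations are additivity in $V$ and the \emph{double point relations}
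\begin{equation}\label{e:dp}
[W_0]=[D_1]+[D_2]-[\Pb_{D_1\cap D_2}(\Oc(D_1)\oplus\Oc)].
\end{equation}
Here $W\to\Pb^1\times X$ is a cycle whose fiber $W_\infty$ is the sum of virtual Cartier divisors $D_1$ and $D_2$. The theory $\Omega_*=\Omega^S_*$ is the quotient of $\PCob_*$ by the ideal of snc relations. We use the following facts from \cite[Chapters 4 and 5]{Ann}.

\begin{enumerate}
\item[(a)] There are projective pushforwards, quasi-smooth pullbacks and cross products, with the usual compatibilities. The ring $\PCob^*(X)$ of projective quasi-smooth $X$-schemes acts on $\PCob_*(X)$, and the action $\bullet$ satisfies the projection formula. The two groups agree when $X$ is smooth.
\item[(b)] The projective bundle formula holds. Vector bundles have nilpotent Chern classes obeying the Whitney formula and the splitting principle. The top Chern class $e(\Fc)$ is the class of the derived zero locus of any section. There is a formal group law
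\[
F(x,y)=x+y+xy\,F_{11}(x,y)
\]
with $e(\Lc_1\otimes\Lc_2)=F(e(\Lc_1),e(\Lc_2))$, which makes the theory $\Lb$-linear.
\item[(c)] For a projective bundle $p\colon\Pb(\Fc)\to Y$, the unit of $\PCob^*(Y)$ is in the image of $p_!$. For the derived blowup $B$ of $Y$ along $C$, with exceptional divisor $\Ec=\Pb(N_{C/Y})$,
\[
1-[B\to Y]=[\Pb_C(N_{C/Y}\oplus\Oc)\to Y]-[\Pb_\Ec(\Oc(-1)\oplus\Oc)\to Y].
\]
\end{enumerate}

We write $1_V$ for the fundamental class of a quasi-smooth $V$, and $D^!$ for pullback along a derived regular embedding $D\to Y$. Given maps $Y_1,Y_2\to P$ with $P$ smooth, pulling back the cross product along the diagonal defines classes $\alpha_1\times_P\alpha_2\in\PCob_*(Y_1\times_PY_2)$. This product commutes with pushforwards and has $1_P$ as its unit.

\begin{lem}\label{l:blowup}
If $\pi\colon B\to Y$ is a derived blowup with center of positive virtual codimension, then $\pi_*$ is surjective on $\PCob_*$.
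\end{lem}
\begin{proof}
By (c), the class $\alpha-\pi_*\pi^!\alpha$ comes from the center, and every class on the center comes from the exceptional divisor.
\end{proof}

\subsection{Sums of divisors}

The next identity is imposed as a relation in the version of bordism used in \cite{AnnS}. We derive it from \eqref{e:dp}.

\begin{lem}\label{l:sum}
Let $D=D_1+D_2$ be a sum of virtual Cartier divisors on $Y$, and put $e_i=e(\Oc(D_i))$. For $\alpha\in\PCob_*(Y)$, we have
\[
D^!\alpha=D_1^!\alpha+D_2^!\alpha+F_{11}(e_1,e_2)\bullet(D_1\cap D_2)^!\alpha
\]
in $\PCob_*(D)$, where the terms on the right are pushed forward to $D$.
\end{lem}
\begin{proof}
On $B=(\Pb^n_S)^4$, let $\Lc_1=\Oc(1,-1,0,0)$ and $\Lc_2=\Oc(0,0,1,-1)$. Let $Y_n$ be the total space of $\Lc_1\oplus\Lc_2$. Every pair of virtual Cartier divisors is pulled back from the two coordinate divisors of some $Y_n$. Applying $-\times_{Y_n}\alpha$, we reduce to $Y=Y_n$ and $\alpha=1_Y$. Then $D_1\cap D_2=B$.

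Blow up $\Pb^1\times Y$ along $\infty\times B$, and let $W$ be the strict transform of $\Pb^1\times D$. It is a Cartier divisor in a smooth scheme, hence a cycle on $\Pb^1\times D$. We have $W_0=D$. The fiber $W_\infty$ is the sum of the Cartier divisor $D_1\sqcup D_2$ and a bundle of line pairs over $B$. Thus \eqref{e:dp} gives
\[
1_D=[D_1]+[D_2]+(B\to D)_*\vartheta_n
\]
for classes $\vartheta_n\in\PCob^*(B)$ that are compatible as $n$ varies. They define a series $\vartheta\in\PCob^*(S)[[x_1,\dots,x_4]]$. Pushing forward to $Y$ and restricting to the zero section gives $F(e_1,e_2)=e_1+e_2+e_1e_2\vartheta$. Since $e_1,e_2$ are part of a coordinate system of this power series ring, $\vartheta=F_{11}(e_1,e_2)$.
\end{proof}

\begin{cor}\label{c:snc}
The quotient map $\PCob_*\to\Omega_*$ is an isomorphism.
\end{cor}
\begin{proof}
Let $D=\sum n_iD_i$ be an $S$-snc divisor. For a series $f=\sum x_if_i$ in $\Lb[[x_1,\dots,x_r]]$, set
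\[
\langle f\rangle=\sum_i(D_i\to D)_*\big(f_i(e_1,\dots,e_r)\bullet1_{D_i}\big).
\]
This is independent of the $f_i$, because $e_j\bullet1_{D_i}$ and $e_i\bullet1_{D_j}$ are both represented by $D_i\cap D_j$. The snc relation of \cite[\S4.2]{Ann} says that $1_D=\langle[n_1]_Fx_1+_F\dots+_F[n_r]_Fx_r\rangle$. If $D=D_1+D'$ and $1_{D'}=\langle f'\rangle$ is the relation for $D'$, Lemma \ref{l:sum} gives
\[
1_D=\langle x_1+f'+x_1f'F_{11}(x_1,f')\rangle=\langle F(x_1,f')\rangle .
\]
So the snc relations hold in $\PCob_*$, by induction on $\sum n_i$.
\end{proof}

From now on we write $\Omega_*$ for both theories.

\subsection{The excess formula}

The deformation in the following proof is that of virtual excess intersection theory \cite{KhE}. What matters for us is that it takes place over $V$ itself.

\begin{lem}\label{l:excess}
Let $V\to Y$ be a derived regular embedding with normal bundle $N$, and let $f\colon T\to Y$ be a projective morphism from a variety. Suppose that the classical preimage $E\subset T$ of $V$ is an effective Cartier divisor or all of $T$. Let $g\colon E\to V$ be the induced map. Then $Q=g^*N/N_{E/T}$ is a vector bundle, and
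\[
V^!f_*\alpha=g_*\big(e(Q)\bullet E^!\alpha\big)\in\Omega_*(V)
\]
for all $\alpha\in\Omega_*(T)$.
\end{lem}
\begin{proof}
Local equations of $V$ generate the ideal of $E$. Hence $g^*N^\vee\to N^\vee_{E/T}$ is surjective, and $Q$ is a vector bundle.

Let $M$ be the deformation to the normal bundle of $V$ \cite{KRy}: the complement of the strict transform of $\infty\times Y$ in the derived blowup of $\Pb^1\times Y$ along $\infty\times V$. It is quasi-smooth over $Y$. There is a derived regular embedding $\Pb^1\times V\to M$, with fibers $V\to Y$ over $0$ and $V\to N$ over $\infty$. Define $M'$ in the same way for $E\subset T$. By the surjectivity just noted, the universal property of derived blowups gives a map $M'\to M$. It is $f$ away from $\infty$, and the fiberwise injective linear map $N_{E/T}\to N$ over $\infty$.

Put $W=M'\times_M(\Pb^1\times V)$. This is quasi-smooth over $T$. It is closed in $M'$ with the same underlying set as $\Pb^1\times E$, so it is projective over $\Pb^1\times V$. Its fiber over $0$ is $T\times_YV$. Its fiber over $\infty$ is $N_{E/T}\times_NV\simeq E\times_QE$, the derived zero locus of the zero section of $Q$, which maps to $T$ and $V$ through $E$. For a cycle $\alpha=[Z\to T]$, the claim is relation \eqref{e:dp} for $W\times_TZ$, with $D_2=\emptyset$.
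\end{proof}

\section{Monomialization}\label{s:mono}

The goal of this section is to lift the fundamental class of a projective space to an arbitrary modification. All schemes and fiber products in it are classical.

\subsection{Boundaries and toric towers}

\begin{defn}
A \emph{boundary} on a variety $Y$ is a finite family $(D_i)$ of effective Cartier divisors such that, at each point $y$, the equations of the members through $y$ form a regular sequence. The intersection of these members is the \emph{stratum} $D_y$. A Cartier divisor is \emph{monomial} if it is an integral combination of the $D_i$. A nonzero rational function $g$ is \emph{monomial} if $\dv(g)$ is.

We call $g$ \emph{transversal} if $\dv(g)=M+H$, where $M$ is monomial, $H$ is effective, and adjoining $H$ to $(D_i)$ gives a boundary. Equivalently, at each $y$ we have $g=mh$, where $m$ is an equation of $M$ and $h\in\Oc_{Y,y}$ restricts to a nonzerodivisor on $D_y$. We call $M$ the \emph{monomial part} of $g$.
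\end{defn}

A \emph{tower} is a composition of blowups along nowhere dense regular embeddings. A \emph{toric blowup} is the blowup of $D_i\cap D_j$ for some $i\neq j$. We equip it with the exceptional divisor $D_0$, the pullbacks of $D_i$ and $D_j$ minus $D_0$, and the pullbacks of the other members.

This family is again a boundary (cf.\ \cite{Har}). Indeed, if $x_1,x_2,\dots$ are the old equations, a chart has the form $\Oc[w]/(x_1w-x_2)$, with new equations $x_1,w,x_3,\dots$. Its quotient by $x_1$ is $(\Oc/(x_1,x_2))[w]$, and nothing changes where $x_1$ is invertible.

A \emph{toric tower} $Y'\to Y$ is a composition of toric blowups. It preserves monomial divisors. It also preserves transversal functions, as one sees by adjoining $H$ to the boundary. Near $y\in Y$, the $r$ boundary equations give a map $Y\to\Ab^r_\Zb$. The charts above show inductively that, over a neighborhood of $y$,
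\begin{equation}\label{e:toric}
Y'=Y\times_{\Ab^r_\Zb}\Tb
\end{equation}
for a smooth toric modification $\Tb\to\Ab^r_\Zb$, with boundary pulled back from $\Tb$.

Two monomial divisors are \emph{comparable} if near each point their difference, or its negative, is effective. The next lemma is due to Goward and Harris \cite{Gow,Har}.

\begin{lem}\label{l:comparable}
Finitely many monomial divisors become pairwise comparable on a toric tower.
\end{lem}
\begin{proof}
It suffices to treat one difference $\sum m_iD_i$. Call $(i,j)$ bad, of weight $m_i-m_j$, if $m_i>0>m_j$ and $D_i$ meets $D_j$. Blow up a bad pair $(i,j)$ of maximal weight. This separates the pair, and $D_0$ receives the coefficient $m_i+m_j$, which lies strictly between $m_j$ and $m_i$. A member meeting $D_0$ met both $D_i$ and $D_j$ before, so each new bad pair has smaller weight. Hence the process terminates.
\end{proof}

\begin{lem}\label{l:newton}
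Let $g=\sum_jg_j$ be a nonempty finite sum of monomial functions. Let $Y'\to Y$ be a toric tower on which the $\dv(g_j)$ are pairwise comparable, and let $M'$ be their minimum. Let $y\in Y$ satisfy one of the following conditions.
\begin{enumerate}
\item No two $g_j$ have the same multiplicities along all boundary members through $y$.
\item Near $y$ we have $Y=B\times\Gb_m$, the boundary comes from $B$, and $g_j=b_jt^j$, where $b_j$ is monomial on $B$ and $t$ is the coordinate of $\Gb_m$.
\end{enumerate}
Then $g$ is transversal, with monomial part $M'$, at every point $y'$ over $y$.
\end{lem}
\begin{proof}
In case (1), write $g_j=u_jx^{a_j}$ near $y$, with units $u_j$ and distinct $a_j\in\Zb^r$. Under \eqref{e:toric}, the point $y'$ maps to a torus orbit $O\subset\Tb$ over the origin. The stratum of $y'$ is locally $D_y\times_\Zb O$.

Choose $k$ such that $g_k$ is an equation of $M'$ at $y'$. Each $x^{a_j-a_k}$ is regular along $O$, and restricts to zero or to a character of $O$. The characters that occur are distinct, and $j=k$ gives the trivial one. Thus $g/x^{a_k}$ restricts to a Laurent polynomial over $D_y$ with a unit coefficient. Such a polynomial is a nonzerodivisor.

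Case (2) is the same, with a stratum of $B$ in place of $D_y$ and the torus $\Gb_m\times O$ in place of $O$.
\end{proof}

\subsection{Adding a variable}

\begin{defn}
A variety $B$ is \emph{monomializable} if, for every finite set of Cartier divisors on $B$, there is a tower $B'\to B$ with a boundary for which their pullbacks are monomial.
\end{defn}

\begin{ex}\label{x:bases}
The spectrum of a field or a Dedekind domain is monomializable: take as boundary the closed points in the supports. Embedded resolution shows that $S$ is also monomializable if it is excellent and either of characteristic $0$ \cite{Tem} or of dimension at most $3$ \cite{CJS}.
\end{ex}

\begin{thm}\label{t:mono}
If $B$ is monomializable and $\Lc$ is a line bundle on $B$, then $Y=\Pb_B(\Lc\oplus\Oc)$ is monomializable.
\end{thm}
\begin{proof}
Let $K$ be the function field of $B$, and let $Z_0,Z_\infty$ be the two standard sections. The function field of $Y$ is $K(t)$, where $\dv(t)=Z_0-Z_\infty+\Delta$ for a divisor $\Delta$ pulled back from $B$. Every Cartier divisor on $Y$ is a combination of $Z_\infty$, a divisor from $B$, and divisors of polynomials in $K[t]$. Fix finitely many divisors on $B$, including $\Delta$. It suffices to prove the following.

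\smallskip
\emph{Claim. Let $\Sigma$ and $\Phi$ be finite sets of nonzero elements of $K[t]$. There is a tower over $Y$ with a boundary for which $Z_0$, $Z_\infty$, the fixed divisors and the elements of $\Sigma$ are monomial, and each element of $\Phi$ is transversal.}
\smallskip

We induct on the largest degree $d$ occurring in $\Sigma$, and then on the number of elements of $\Sigma$ of that degree. The set $\Phi$ is arbitrary at every stage.

Suppose that $\Sigma\subset K$. Choose a tower $B'\to B$ that monomializes the fixed divisors, the elements of $\Sigma$, and the nonzero coefficients of the elements of $\Phi$. Give $Y\times_BB'$ the pulled back boundary together with $Z_0$ and $Z_\infty$. Each $g\in\Phi$ is a sum of monomial functions $b_jt^j$. Condition (1) of Lemma \ref{l:newton} holds on $Z_0\cup Z_\infty$, and condition (2) holds elsewhere after trivializing $\Lc$. Lemmas \ref{l:comparable} and \ref{l:newton} settle this case.

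Now let $f\in\Sigma$ have degree $d\geq1$. Expand each $g\in\Phi$ as
\begin{equation}\label{e:expand}
g=\sum_ja_{g,j}f^j,\qquad a_{g,j}\in K[t],\quad\deg a_{g,j}<d,
\end{equation}
omitting zero terms. Apply the induction hypothesis to
\[
\Sigma'=(\Sigma\setminus\{f\})\cup\{a_{g,j}\},\qquad\Phi'=\Phi\cup\{f\}.
\]
On the resulting tower $Y_1$, the function $f$ is transversal, say $\dv(f)=M_f+Z$. Adjoin $Z$ to the boundary. Then all of $\Sigma$ is monomial, and $a_{g,j}f^j$ is a monomial function with multiplicity $j$ along $Z$. Choose a toric tower $\pi\colon Y_2\to Y_1$ on which the divisors of all these terms are pairwise comparable. We check that each $g\in\Phi$ is transversal on $Y_2$.

At points over $Z$, this follows from Lemma \ref{l:newton}(1), and the monomial part is the minimum $M'_g$ of the divisors of the terms in \eqref{e:expand}. Over $Y_1\setminus Z$, the map $\pi$ is a toric tower for the old boundary. So $g$ stays transversal there, with monomial part $\pi^*M_g$, where $M_g$ is its old monomial part.

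It remains to see that the local multiplicity along each boundary member $D$ of $Y_2$ is constant. If $D$ occurs in the monomial divisor $\pi^*Z$, it lies over $Z$, and the multiplicity is that of $M'_g$. Otherwise, the regular sequence condition shows that no generic point of $D$ lies over $Z$. The multiplicity at a point of $D$ can be read off at a generic point specializing to it, where $h$ and the other boundary equations are units. It is therefore that of $\pi^*M_g$.
\end{proof}

Let $R$ be a product of projective spaces over $S$. On a stage of a tower over $R$, call a line bundle \emph{tautological} if it lies in the group generated by $\mathrm{Pic}(R)$ and the exceptional divisors created so far. Call the tower \emph{split} if each center is the zero locus of a regular section of a direct sum of tautological line bundles.

\begin{cor}\label{c:products}
If $S$ is monomializable, then so is $R$. If $S$ is the spectrum of a field, the tower can be chosen split, with all $\Oc(D_i)$ tautological.
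\end{cor}
\begin{proof}
Write $R=\Pb^n\times R_1$ with $n\geq1$. The blowup of $R$ along $\{\text{point}\}\times R_1$ is $\Pb(\Oc(1)\oplus\Oc)$ over $\Pb^{n-1}\times R_1$. So Theorem \ref{t:mono} applies inductively.

For the second claim, this first center is cut out by sections of $\Oc(1)$, and all line bundles on the blowup are tautological. Every later center is pulled back from the previous induction step or is an intersection of two boundary members. Apart from those arising in toric blowups, the new members are $Z_0$, $Z_\infty$ and the divisors $\dv(f)-M_f$. All of these are tautological.
\end{proof}

\begin{cor}\label{c:lift}
Suppose that $S$ is monomializable. If $P\subset R$ is open and $T\to P$ is a modification, then $1_P$ lies in the image of $\Omega_*(T)$.
\end{cor}
\begin{proof}
The variety $T$ is the closure of the graph of a rational map $[f_0:\dots:f_m]$. Choose a tower $R'\to R$ on which the divisors of the nonzero $f_i$ are monomial and pairwise comparable. The rational map is a morphism on $R'$, so $R'|_P\to P$ factors through $T$. Classical and derived blowups along regular embeddings agree, so Lemma \ref{l:blowup} applies.
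\end{proof}

\section{D\'evissage}\label{s:dev}

For the rest of the article, $S$ is monomializable. We now show that identities in bordism can be tested on sufficiently fine modifications of subvarieties.

\begin{thm}\label{t:dev}
Let $X_1,\dots,X_n$ be the irreducible components of a derived scheme $X$, with their reduced structures. Then $\bigoplus_i\Omega_*(X_i)\to\Omega_*(X)$ is surjective.
\end{thm}
\begin{proof}
It suffices to lift $1_V$ when $X=V$ is quasi-smooth. Embed $V$ as a nowhere dense closed derived subscheme of an open $P\subset\Pb^N_S$. Let $I$ be the ideal of $V_\cl$. Choose ideals $\mathfrak p_1,\dots,\mathfrak p_m$ of reduced components of $V$, with repetitions allowed, such that $\mathfrak p_1\cdots\mathfrak p_m\subset I$. Put $I_j=I+\mathfrak p_1\cdots\mathfrak p_j$, so that $I_0=\Oc_P$ and $I_m=I$.

Let $T\to P$ be the blowup of the product of the $I_j$. Then $I_j\Oc_T=I_{j-1}\Oc_T(-E_j)$ for effective Cartier divisors $E_j$, and $E=\sum E_j$ is the classical preimage of $V$. As $\mathfrak p_jI_{j-1}\subset I_j$, the ideal $\mathfrak p_j$ vanishes on $E_j$. Thus $E_j$ maps to a reduced component of $V$.

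By Corollary \ref{c:lift}, some $\tau\in\Omega_*(T)$ lifts $1_P$. By Lemma \ref{l:excess}, $1_V$ is the pushforward of $e(Q)\bullet E^!\tau$. By repeated use of Lemma \ref{l:sum}, this is a sum of classes coming from the $E_j$.
\end{proof}

\begin{cor}\label{c:test}
Choose a modification $Y'\to Y$ for every closed subvariety $Y\subset X$. Then the images of the groups $\Omega_*(Y')$ generate $\Omega_*(X)$.
\end{cor}
\begin{proof}
By Noetherian induction and Theorem \ref{t:dev}, we may assume that $X=Y$ is a variety and that the claim holds for its proper closed subsets. The modification $Y'$ is the closure of the graph of $[s_0:\dots:s_m]$, for sections $s_i$ of a line bundle. Let $B\subset\Pb^m\times Y$ be the derived blowup along their derived zero locus. Then $Y'$ is a reduced component of $B$, and the other components lie over the zero locus. Apply Lemma \ref{l:blowup}, and then Theorem \ref{t:dev} to $B$.
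\end{proof}

Given an open subset $Y^\circ\subset Y$, call a class in $\Omega_*(Y)$ \emph{negligible} if it comes from the reduced complement of $Y^\circ$. By Theorem \ref{t:dev}, this includes every class pushed forward from a derived scheme whose image misses $Y^\circ$.

\begin{lem}\label{l:chern}
Let $Q_1,Q_2$ be vector bundles on $Y$ with the same class in $K^0(Y^\circ_\cl)$. Then their Chern classes, and hence their Euler classes, act in the same way on $\Omega_*(Y)$ modulo negligible classes.
\end{lem}
\begin{proof}
By Corollary \ref{c:test} and the projection formula, we may assume that $Y$ is a variety with $Y^\circ\neq\emptyset$, and we may replace it by any modification.

Suppose first that $Q_1\cong Q_2$ over $Y^\circ$. After a modification, both bundles have complete flags that correspond under this isomorphism. The Whitney formula reduces us to line bundles. After another modification, the isomorphism is a rational section of $Q_2\otimes Q_1^\vee$ with divisor $B_1-B_2$, where the $B_i$ are effective Cartier divisors missing $Y^\circ$. By the formal group law, $e(Q_2)-e(Q_1)$ lies in the ideal generated by the $e(\Oc(B_i))$. This proves the claim in the first case.

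In general, the equality in $K^0$ follows from finitely many short exact sequences of vector bundles on $Y^\circ$. After twisting by a power of an ample line bundle on $Y$, each sequence is pulled back from a flag variety. All of them therefore extend to a modification of $Y$. By the first case, the action of the total Chern class does not depend on the extension chosen. The Whitney formula finishes the proof.
\end{proof}

\section{The localization sequence}\label{s:loc}

Fix a closed embedding $Z\to X$ with open complement $U$, and set
\[
G=\Omega_*(X_\cl)/\operatorname{im}\Omega_*(Z_\red).
\]
Pushing forward to $X$ and restricting to $U$ defines a map $r\colon G\to\Omega_*(U)$. In this section we construct its inverse.

Choose a closed embedding of $X$ into an open subscheme $H$ of a projective space. For $Y$ over $H$, let $Y^\circ$ be the preimage of $H\setminus Z$. Negligible classes are understood with respect to these open sets.

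\subsection{Charts}

Let $V\to U$ be a cycle of constant virtual dimension. By an \emph{embedding} of $V$ we mean a nowhere dense closed embedding $V\to P^\circ$ over $H$, where $P=H\times R$ and $R$ is a product of projective spaces. Embeddings exist and are derived regular. Fix one, with normal bundle $N$.

\begin{defn}
A \emph{chart} $(Y,E,Q)$ consists of a projective morphism $Y\to P$, a derived regular embedding $E\to Y$, an $H$-morphism $E\to X_\cl$, and a vector bundle $Q$ on $E$. We require that
\begin{enumerate}
\item $E^\circ_\cl$ is the classical preimage of $V_\cl$ in $Y^\circ_\cl$;
\item $[Q]+[N_{E/Y}]=[N]$ in $K^0(E^\circ_\cl)$.
\end{enumerate}
Its \emph{operator} $\Gamma\colon\Omega_*(Y)\to G$ sends $\alpha$ to the pushforward of $e(Q)\bullet E^!\alpha$. A \emph{presentation} of $V$ is a chart together with a class $\tau\in\Omega_*(Y)$ lifting $1_P$. Its \emph{value} is $\Gamma(\tau)$.
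\end{defn}

\begin{lem}\label{l:exist}
Let $V\to M$ be a morphism to a classical projective $S$-scheme. There is a presentation such that the induced map $E^\circ\to V_\cl\to M$ is defined and extends to $E$, and such that $r(\Gamma(\tau))=[V\to U]$.
\end{lem}
\begin{proof}
Let $T_0$ be the blowup of $P$ along the scheme-theoretic closure of $V_\cl$. Let $E_0^\circ\subset T_0^\circ$ be the exceptional divisor, and let $E_0$ be its scheme-theoretic closure in $T_0$. Then $E_0$ maps to $X_\cl$. Lemma \ref{l:excess} provides an excess bundle $Q^\circ$ on $E^\circ_0$. Up to a twist by a line bundle on $T_0$, it is pulled back along a map to a Grassmannian $\mathrm{Gr}$.

Let $W\subset E_0\times M\times\mathrm{Gr}$ be the closure of the graph of $E_0^\circ\to M\times\mathrm{Gr}$. The proper map $W\to E_0$ is an isomorphism over $E_0^\circ$. By \cite[I, 5.7.12]{RG}, it is dominated by the blowup $E_1$ of $E_0$ along a center disjoint from $E_0^\circ$.

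Blow up $T_0$ along the same center, so that the strict transform of $E_0$ is $E_1$. Then blow up $E_1$. We obtain a modification $Y\to P$ with $Y^\circ=T_0^\circ$. Its last exceptional divisor $E$ extends $E_0^\circ$ and maps to $W$. Hence $E$ maps to $X_\cl$ and to $M$, and $Q^\circ$ extends to a bundle $Q$ on $E$. Corollary \ref{c:lift} supplies $\tau$. The formula for $r(\Gamma(\tau))$ is Lemma \ref{l:excess} over $P^\circ$.
\end{proof}

\begin{lem}\label{l:unique}
Any two presentations for the same embedding have the same value.
\end{lem}
\begin{proof}
Denote them by $(Y_k,E_k,Q_k,\tau_k)$, for $k=1,2$. The class $\tau_1\times_P\tau_2$ on $Y_1\times_PY_2$ pushes forward to $\tau_1$ and to $\tau_2$. So it suffices to show that the two operators agree on classes from $Y_1\times_PY_2$. By Corollary \ref{c:test}, we need only prove
\[
\Gamma_1(f_{1*}\alpha)=\Gamma_2(f_{2*}\alpha),\qquad\alpha\in\Omega_*(T),
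\]
for a variety $T$ with projective $P$-morphisms $f_k\colon T\to Y_k$. We may first replace $T$ by a modification. Both sides vanish if $T^\circ=\emptyset$, so assume otherwise.

Let $E'_k\subset T$ be the classical preimage of $E_k$, and let $E'$ be the classical intersection of $E'_1$ and $E'_2$. By condition (1), these three subschemes agree on $T^\circ$. Either they all equal $T$, or after a modification they are all effective Cartier divisors.

By Lemma \ref{l:excess}, $\Gamma_k(f_{k*}\alpha)$ is the pushforward of $e(Q'_k)\bullet(E'_k)^!\alpha$, where $Q'_k$ is the sum of $Q_k$ and an excess bundle. In the divisorial case, $E'_k-E'$ is an effective Cartier divisor missing $T^\circ$. Lemma \ref{l:sum} then lets us replace $(E'_k)^!\alpha$ by $(E')^!\alpha$, up to a negligible class. In both cases, therefore, $\Gamma_k(f_{k*}\alpha)$ is the pushforward of $e(Q'_k)\bullet(E')^!\alpha$.

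The two maps $E'\to X_\cl$ coincide, since both are restrictions of $T\to H$. By condition (2), both $Q'_k$ have class $[N]-[N_{E'/T}]$ on $(E')^\circ$. Lemma \ref{l:chern} gives the desired equality.
\end{proof}

\subsection{Change of embedding and base change}

One construction will give both the independence of the embedding and the bordism relations.

\begin{lem}\label{l:basechange}
Let $V\to M\leftarrow M'$ be morphisms, with $M$ and $M'$ smooth and projective over $S$. Choose a closed embedding of $M'$ into a product of projective spaces $R'$, and embed $V'=V\times_MM'$ in $P^\circ\times R'$. Let $(Y,E,Q,\tau)$ be a presentation of $V$ as in Lemma \ref{l:exist}, with extension $\varphi\colon E\to M$. Then $V'$ has a presentation whose value is the pushforward of
\begin{equation}\label{e:value}
\varphi^*[M'\to M]\bullet e(Q)\bullet E^!\tau .
\end{equation}
\end{lem}
\begin{proof}
Put $E'=E\times_MM'$. The closed embedding $E'\to Y\times R'$ is derived regular, since $E'$ is quasi-smooth over $Y$. We claim that $(Y\times R',E',Q|_{E'},\tau\times1_{R'})$ is a presentation.

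Condition (1) follows from the same condition for $E$. For (2), the classes of the normal bundles of $V'$ and $E'$ are obtained from those of $V$ and $E$ by adding the same term $[T_{R'}]+[T_M]-[T_{M'}]$. Finally, $(E')^!(\tau\times1_{R'})$ is the pullback of $E^!\tau$ along $E'\to E$. Pushing it back to $E$ gives \eqref{e:value}.
\end{proof}

\begin{prop}\label{p:rho}
The value $\rho(V)\in G$ of a presentation depends only on the cycle $V\to U$. It defines a homomorphism $\rho\colon\Omega_*(U)\to G$.
\end{prop}
\begin{proof}
Consider embeddings with $P=H\times R_1$ and $P=H\times R_2$. Apply Lemma \ref{l:basechange} to the first, with $M=M'=R'=R_2$. Together with Lemma \ref{l:unique}, it shows that the first embedding gives the same value as the joint embedding into $H\times R_1\times R_2$. By symmetry, so does the second.

Formula \eqref{e:value} now computes $\rho(V\times_MM')$. Consequently, any linear relation among classes $[M'\to M]$ in $\PCob^*(M)$ also holds among the elements $\rho(V\times_MM')$. Taking $M=S\sqcup S$ proves additivity.

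It remains to show that each double point relation is pulled back from one on a smooth projective $M$, with smooth terms. Let $W\to\Pb^1\times U$ be a cycle with $W_\infty=D_1+D_2$. Write $D_i$ as the zero locus of a section $s_i$ of $\Lc_i$. Then $(\Lc_1\otimes\Lc_2,s_1s_2)\simeq(\Oc(1),x_0)$, where $x_0$ is the equation of $\infty$ \cite{KRy}. Choose a map from $W$ to $R_0=\Pb^n\times\Pb^n$ that pulls $\Lc=\Oc(1,-1)$ back to $\Lc_1$.

Let $M$ be the blowup of $\Pb^1\times\Pb_{R_0}(\Lc\oplus\Oc)$ along the zero section of $\Lc$ over $\infty$. Its fiber $M_0$ is smooth. Its fiber $M_\infty$ is the sum of the exceptional divisor $\Delta_1$ and the strict transform $\Delta_2$, which are smooth and meet transversally. The hypersurface $u_1u_2=x_0$ in the total space of $\Lc\oplus\Lc^\vee(1)$ over $\Pb^1\times R_0$ is an open subscheme of $M$, on which $\Delta_i$ is given by $u_i=0$.

The sections $(s_1,s_2)$ therefore define a map $W\to M$ over $\Pb^1$ that pulls $\Delta_i$ back to $D_i$. The four terms of \eqref{e:dp} for $W$ are the pullbacks of the four terms for $M$, as required.
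\end{proof}

\subsection{Proof of the localization theorem}

\begin{thm}\label{t:loc}
Let $S$ be monomializable. For every closed embedding $i\colon Z\to X$ with open complement $j\colon U\to X$, the sequence
\[
\Omega_*(Z)\xrightarrow{i_*}\Omega_*(X)\xrightarrow{j^!}\Omega_*(U)\to0
\]
is exact. Moreover, $\Omega_*(X_\cl)\to\Omega_*(X)$ is an isomorphism.
\end{thm}
\begin{proof}
Lemma \ref{l:exist} gives $r\circ\rho=\mathrm{Id}$. Conversely, let $\bar V\to X_\cl$ be a cycle, and embed it as a nowhere dense closed derived subscheme of some $P=H\times R$. Then $(P,\bar V,0,1_P)$ is a presentation of $\bar V^\circ$ with value $[\bar V\to X_\cl]$. Hence $\rho\circ r=\mathrm{Id}$.

The isomorphism $r$ factors as $G\to\Omega_*(X)/i_*\Omega_*(Z)\to\Omega_*(U)$. The first map is surjective by Theorem \ref{t:dev}, so both maps are bijective. This proves exactness. The last claim is the case $Z=\emptyset$.
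\end{proof}

Theorem A follows by Example \ref{x:bases}. If $S'$ is regular and quasi-projective over $S$, then a derived $S'$-scheme is quasi-smooth over $S'$ if and only if it is quasi-smooth over $S$ \cite[\S3.3]{Ann}. By Corollary \ref{c:snc}, the two bordism theories agree up to grading, so localization holds over $S'$ as well.

\begin{cor}
If $q\colon A\to X$ is a torsor under a vector bundle, then $q^!\colon\Omega_*(X)\to\Omega_*(A)$ is an isomorphism.
\end{cor}
\begin{proof}
Write $A=\Pb(\Fc')\setminus\Pb(\Fc)$, with $\Fc'/\Fc\simeq\Oc$. The divisor $\Pb(\Fc)$ is cut out by a section of $\Oc(1)$. In the projective bundle formula for $\Pb(\Fc')$, the image of $\Omega_*(\Pb(\Fc))$ thus consists of all summands except the pullback of $\Omega_*(X)$. Apply Theorem \ref{t:loc}.
\end{proof}

\section{The generalized degree formula}\label{s:deg}

Localization reduces questions of generation to generic points. There we need to know that $\Lb$ surjects onto the bordism of a field. This is part of the statement sketched in \cite{Buc}. We include a proof, since split towers provide a short one.

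\subsection{The bordism of a field}

\begin{lem}\label{l:pb}
Let $\Fc$ be a vector bundle of rank $n\geq1$ on $Y$. Let $\Lambda\subset\PCob^*(Y)$ be an $\Lb$-subalgebra containing its Chern classes. For $p\colon\Pb(\Fc)\to Y$ and $\xi=e(\Oc(1))$, we have $p_!(\Lambda[\xi])=\Lambda$.
\end{lem}
\begin{proof}
The powers $1,\dots,\xi^{n-1}$ span $\Lambda[\xi]$ over $\Lambda$. The diagonal of $\Pb(\Fc)\times_Y\Pb(\Fc)$ is the zero locus of a section of $\Oc(1)\boxtimes(\Fc/\Oc(-1))$. Its class is thus $\sum_{i,j<n}d_{ij}\xi_1^i\xi_2^j$, where $d_{ij}$ is a universal power series over $\Lb$ in the Chern classes of $\Fc$, homogeneous of degree $n-1-i-j$. Since the diagonal acts as the identity, the matrices $(d_{ij})$ and $(p_!\xi^{i+j})$ are mutually inverse.

The determinant of $(d_{ij})$ has degree $0$, so its constant term is an integer. Specializing to the additive law and a trivial bundle shows that this integer is $\pm1$. As Chern classes are nilpotent, $(d_{ij})$ is invertible over $\Lambda$. Hence $p_!\xi^i\in\Lambda$, and $p_!(\sum_jd_{0j}\xi^j)=1$.
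\end{proof}

\begin{prop}\label{p:field}
For every field $k$, the map $\Lb\to\Omega^k_*(\Spec k)$ is surjective.
\end{prop}
\begin{proof}
For a stage $Y$ of a split tower over a product of projective spaces $R$, let $\Lambda(Y)$ be the $\Lb$-algebra generated by Euler classes of tautological line bundles. Let $\pi\colon B\to Y$ be the next blowup, along the zero locus of a section of $\Fc$. Then $B$ is the zero locus of a section of $\Fc/\Oc(-1)$ in $\Pb(\Fc)$ \cite[\S3.4]{Ann}. Lemma \ref{l:pb} gives $\pi_!\Lambda(B)\subset\Lambda(Y)$.

By the blowup formula (c), $1-\pi_!1$ is a multiple of the nilpotent class $e(\Fc)$. So $\pi_!1$ is a unit of $\Lambda(Y)$, and $\pi_!\Lambda(B)=\Lambda(Y)$. For any split tower $R'\to R$, it follows that some $\tau\in\Lambda(R')$ lifts $1_R$. Using Lemma \ref{l:pb} once more, every element of $\Lambda(R')$ pushes forward to the image of $\Lb$ in $\Omega^k_*(\Spec k)$.

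Now let $V_0$ be projective and quasi-smooth over $k$. Choose an iterated flag bundle $V\to V_0$ such that the class of the cotangent complex of $V$ in $K^0(V)$ is a combination of line bundles. By Lemma \ref{l:pb}, $1_{V_0}$ is the pushforward of $\eta\bullet1_V$, where $\eta$ is a polynomial over $\Lb$ in Euler classes of line bundles.

Embed $V$ as a nowhere dense closed derived subscheme of some $R$, in such a way that all these line bundles extend to $R$. Then $\eta$ extends to $\Lambda(R)$. The class of the normal bundle, of rank $c$ say, extends to a combination $\nu$ of line bundles on $R$.

By Corollary \ref{c:products} and Lemma \ref{l:comparable}, there is a split tower $R'\to R$ on which the classical preimage of $V$ is a Cartier divisor $E$ with $\Oc(E)$ tautological. By Lemma \ref{l:excess}, $[V_0]$ is the pushforward of
\[
\eta\cdot c_{c-1}\big(\nu-[\Oc(E)]\big)\cdot e(\Oc(E))\cdot\tau\in\Lambda(R').
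\]
It therefore lies in the image of $\Lb$.
\end{proof}

\subsection{Generators of bordism}

Every variety $Y$ has a dense open subset that is quasi-smooth over $S$, because its embedding in a smooth scheme is regular at the generic point. By Theorem \ref{t:loc}, the fundamental class of this open subset extends to a homogeneous class $\sigma_Y\in\Omega_*(Y)$. Fix such a class for every $Y$.

\begin{thm}\label{t:degree}
The classes $\sigma_Y$ of the closed subvarieties $Y\subset X$ generate $\Omega_*(X)$ as an $\Lb$-module.
\end{thm}
\begin{proof}
We use Noetherian induction. By Theorem \ref{t:dev}, we may assume that $X$ is a variety, with function field $K$. Let $V\to X$ be a cycle. Its generic fiber is a localization of $V$, hence a derived complete intersection, and so it is quasi-smooth over $K$ \cite[\S3.3]{Ann}. By Proposition \ref{p:field}, its class equals some $a\in\Lb$.

This equality involves finitely many cycles and relations, all of finite presentation. It therefore spreads out to a dense open subset of $X$, on which $[V\to X]-a\sigma_X$ vanishes. By Theorem \ref{t:loc}, this class comes from a proper closed subset.
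\end{proof}

\section{Comparison with Chow groups, $G$-theory and $\MGL$}\label{s:comp}

We deduce Theorem B by the induction that Levine used in characteristic $0$ \cite{Lev}. Let $(h,A)$ be one of the pairs
\[
(G_0,\Zb_m),\qquad\big(H\Zb^\BM_{2*,*}(-/S),\Zb_a\big),\qquad\big(\MGL^\BM_{2*,*}(-/S),\Lb\big).
\]
In the last two cases, $S$ is the spectrum of a field or a Dedekind domain. Here $H\Zb$ is Spitzweck's spectrum \cite{Sp1}, and $\mathbb E^\BM_{a,b}(X/S)=[\Sigma^{a,b}1_X,p^!\mathbb E_S]$ for the structure map $p$.

\subsection{Properties of the target theories}

We need the following three facts.
\begin{enumerate}
\item[(H1)] The theory $h$ is an oriented Borel--Moore homology theory on derived schemes. It satisfies the projective bundle formula, has the formal group law of $A$, and has $h(X_\red)\cong h(X)$.
\item[(H2)] There are exact sequences
\[
h_1(X\setminus W)\xrightarrow{\partial}h(W)\to h(X)\to h(X\setminus W),
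\]
where $h_1$ is $G_1$ or the homology in degrees $(2*+1,*)$. They are compatible with projective pushforward and with the action of cohomology with supports. A unit $f$ has a cohomology class $\{f\}$, which maps $h$ to $h_1$. For the coordinate $t$ of $\Gb_m\subset\Pb^1$, we have $\partial\{t\}=\pm([0]-[\infty])$.
\item[(H3)] For a variety with function field $K$, let $h(K)$ and $h_1(K)$ be the colimits over its dense open subsets. Then $h(K)$ is free over $A$ on the fundamental class $1_K$. The $A$-module $h_1(K)$ is generated by the classes $\{f\}\cdot1_K$, for $f\in K^\times$.
\end{enumerate}

For $G$-theory, these follow from \cite{Qui}. For the motivic theories, (H1) and (H2) come from the six operations and the fundamental classes of \cite{DJK}, extended to quasi-smooth morphisms in \cite{Kh,KRa}. We explain (H3) in the motivic cases.

For $H\Zb$, the relevant cohomology of a field is $\Zb$ in degree $(0,0)$ and $K^\times$ in degree $(1,1)$. Bachmann and Hopkins \cite{BH} prove that $\MGL/(a_1,a_2,\dots)\simeq H\Zb$ over any base, where the $a_i$ are polynomial generators of $\Lb$. This yields a filtration of $\MGL$, stable under base change, with graded pieces $\Lb_n\otimes\Sigma^{2n,n}H\Zb$. It has increasing connectivity and is complete over fields and Dedekind domains (see \cite{Sp2} and \cite[Appendix B]{BKWX}). As in \cite{BH,Sp2}, it follows that $\MGL^{2*,*}(K)=\Lb$, and that the symbols $\{f\}$ generate $\MGL^{2*-1,*}(K)$ over $\Lb$.

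It remains to know that multiplication by $1_K$ identifies this cohomology with Borel--Moore homology. Factor $\Spec K\to S$ through the residue field of its image $s$. Purity for the field extension is a case of absolute purity in equal characteristic \cite[\S1.3]{Deg}. If $s$ is the generic point, continuity finishes the argument. If $i\colon s\to S$ is a closed point of codimension one, we also need the purity map
\[
\Sigma^{-2,-1}i^*\mathbb E\to i^!\mathbb E
\]
to be an equivalence. This is known for $\mathbb E=H\Zb$ \cite{Sp1,FS}, and so it holds for each finite quotient of the filtration of $\MGL$. It follows for $\MGL$ because $i^!$ preserves limits and the filtration is complete over both $S$ and $s$.

\subsection{Proof of Theorem B}

By (H1) and the universal property of bordism \cite[\S6.2]{Ann}, there is an $A$-linear transformation $\theta\colon A\otimes_\Lb\Omega_*\to h$. It preserves pushforwards, quasi-smooth pullbacks and fundamental classes.

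\begin{thm}\label{t:comp}
The transformation $\theta$ is an isomorphism.
\end{thm}
\begin{proof}
By Theorem \ref{t:dev} and (H1), it suffices to treat reduced $X$. By Noetherian induction, assume the result for all proper closed subsets. Let $Y$ be an irreducible component of $X$, with function field $K$. Let $W$ range over the closed subsets of $X$ that miss the generic point of $Y$. Then
\[
h_1(K)\xrightarrow{\partial}\colim_Wh(W)\to h(X)\to h(K)
\]
is exact, and $\theta(\sigma_Y)$ maps to a basis of $h(K)$. Hence $\theta$ is surjective for $X$.

For $f\in K^\times$, let $Y_f\subset\Pb^1\times Y$ be the closure of its graph. Let $\delta(f)\in\colim_W\Omega_*(W)$ be the pushforward of
\[
0^!\sigma_{Y_f}-\infty^!\sigma_{Y_f},
\]
the difference of the pullbacks to the two derived fibers. Both terms push forward to $e(\Oc(1))\bullet\sigma_{Y_f}$ on $Y_f$, so $\delta(f)$ vanishes in $\Omega_*(X)$. Applying (H2) to $\{t\}\cdot\theta(\sigma_{Y_f})$ gives
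\[
\theta(\delta(f))=\pm\partial(\{f\}\cdot1_K).
\]

Suppose now that $\theta(\alpha)=0$. By Theorem \ref{t:degree}, we can write $\alpha=a\sigma_Y+\beta$, with $a\in A$ and $\beta\in\colim_WA\otimes_\Lb\Omega_*(W)$. Restriction to $h(K)$ shows that $a=0$. Thus $\theta(\beta)$ lies in the image of $\partial$. By (H3) and the induction hypothesis, $\beta$ is an $A$-linear combination of classes $\delta(f)$. Therefore $\alpha=0$.
\end{proof}

Finally, $H\Zb^\BM_{2n,n}(X/S)$ is the Chow group $\CH_n(X_\cl)$, graded by dimension relative to $S$ as in \cite[\S20.1]{Ful}. Indeed, by the purity above, the coniveau spectral sequence presents it by the generators $\theta(\sigma_Y)$ with $\dim Y=n$, and the relations $\theta(\delta(f))$ on subvarieties of dimension $n+1$. The generic multiplicities of $\delta(f)$ can be read off in $G_0$, where they are the orders of vanishing of $f$ \cite{Qui}. This completes the proof of Theorem B.

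\section{Conclusion}

Over fields and Dedekind domains, derived algebraic bordism has the basic structure that Levine and Morel found in characteristic $0$. It satisfies localization, homotopy invariance and the generalized degree formula, and it recovers Chow groups, $G_0$ and the geometric part of $\MGL$. For these bases, this settles Problems 1, 2 and 4 of \cite[\S9.1]{Ann}, as well as the homological part of Problem 6.

\subsection{Open problems}
\begin{enumerate}
\item \emph{Arbitrary regular bases.} The proof of Theorem \ref{t:loc} uses monomializability only through Corollary \ref{c:lift}. Does the fundamental class of every regular Noetherian scheme with an ample line bundle lift to all of its modifications? A positive answer would give localization in the full generality asked for in \cite{Ann}.
\item \emph{Bivariant groups.} Our d\'evissage relies on a regular ambient scheme, so it says nothing about $\Omega^*(X\to Y)$ for singular $Y$. To what extent do these groups satisfy localization in $X$ after passing to modifications of $Y$?
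\end{enumerate}

\begin{thebibliography}{99}
\small

\bibitem{Ann} T. Annala, \emph{Derived Algebraic Cobordism}, PhD thesis, University of British Columbia, 2022, arXiv:2203.12096.
\bibitem{AnnS} T. Annala, \emph{Algebraic Spivak's theorem and applications}, Geom. Topol. 27 (2023), arXiv:2101.04162.
\bibitem{BH} T. Bachmann and M. J. Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.
\bibitem{BKWX} T. Bachmann, H. J. Kong, G. Wang and Z. Xu, \emph{The Chow $t$-structure on the $\infty$-category of motivic spectra}, Ann. of Math. 195 (2022).
\bibitem{BP} F. Bogomolov and T. Pantev, \emph{Weak Hironaka theorem}, Math. Res. Lett. 3 (1996).
\bibitem{Buc} J. Buchanan, \emph{Algebraic cobordism and the Lazard ring}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.
\bibitem{CD} X. Chen and H. Ding, \emph{Comparison of Lazard ring and diagonal of algebraic cobordism}, arXiv:2612.15456.
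\bibitem{CJS} V. Cossart, U. Jannsen and S. Saito, \emph{Desingularization: Invariants and Strategy}, Lecture Notes in Math. 2270, Springer, 2020.
\bibitem{Dai} S. Dai, \emph{Algebraic cobordism and Grothendieck groups over singular schemes}, Homology Homotopy Appl. 12 (2010).
\bibitem{Deg} F. D\'eglise, \emph{Orientation theory in arithmetic geometry}, arXiv:1111.4203.
\bibitem{DJK} F. D\'eglise, F. Jin and A. A. Khan, \emph{Fundamental classes in motivic homotopy theory}, J. Eur. Math. Soc. 23 (2021).
\bibitem{FS} M. Frankland and M. Spitzweck, \emph{Towards the dual motivic Steenrod algebra in positive characteristic}, arXiv:1711.05230.
\bibitem{Ful} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem{Gow} R. A. Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem{Har} C. Harris, \emph{Monomial principalization in the singular setting}, arXiv:1310.1261.
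\bibitem{Kh} A. A. Khan, \emph{Intersection theory on derived stacks}, arXiv:1909.01332.
\bibitem{KhE} A. A. Khan, \emph{Virtual excess intersection theory}, Ann. K-Theory 6 (2021).
\bibitem{KRa} A. A. Khan and C. Ravi, \emph{Generalized cohomology theories for algebraic stacks}, Adv. Math. 458 (2024).
\bibitem{KRy} A. A. Khan and D. Rydh, \emph{Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.
\bibitem{Lev} M. Levine, \emph{Comparison of cobordism theories}, J. Algebra 322 (2009).
\bibitem{LM} M. Levine and F. Morel, \emph{Algebraic Cobordism}, Springer, 2007.
\bibitem{LS} P. Lowrey and T. Sch\"urg, \emph{Derived algebraic cobordism}, J. Inst. Math. Jussieu 15 (2016).
\bibitem{Mac} S. Mac Lane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. 40 (1936).
\bibitem{Qui} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.
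\bibitem{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).
\bibitem{Sie} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius Manifolds, Vieweg, 2004.
\bibitem{Sp1} M. Spitzweck, \emph{A commutative $\Pb^1$-spectrum representing motivic cohomology over Dedekind domains}, M\'em. Soc. Math. Fr. 157 (2018).
\bibitem{Sp2} M. Spitzweck, \emph{Algebraic cobordism in mixed characteristic}, Homology Homotopy Appl. 22 (2020).
\bibitem{Tem} M. Temkin, \emph{Functorial desingularization over $\mathbf Q$: boundaries and the embedded case}, Israel J. Math. 224 (2018).
\bibitem{Tev} J. Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. 129 (2007).

\end{thebibliography}

\end{document}
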